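# One-counter automata: deciding multiplicity equivalence and learning from Angluin's teacher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equivalence of nondeterministic weighted one-counter automata over a computable field is decidable, and is in PSPACE over ℚ. For unambiguous one-counter automata we prove that equivalence is decidable in polynomial time, and that their languages can be learned in polynomial time from membership queries and ordinary equivalence queries. Deterministic one-counter automata can be learned in the same model with deterministic hypotheses. All four results rest on one structure lemma: a word that cannot be linearly replaced by smaller words is a product of few powers of short words.

## 1. Introduction

### Models

A *one-counter automaton* (OCA) is a nondeterministic automaton with a counter in ℕ, initially 0. Each transition reads one letter and changes the counter by −1, 0 or 1. *Zero transitions* apply when the counter is 0 and do not decrement it. *Positive transitions* apply otherwise. Acceptance depends on the last state and on whether the counter is 0. An OCA is *unambiguous* if every word has at most one accepting run.

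In a *weighted OCA* over a field $K$, initial states, transitions and acceptance conditions carry weights. It computes the function $f:\Sigma^*\to K$ that sums, over the accepting runs on a word, the product of the weights used. This includes probabilistic OCAs and the counting of runs (multiplicities). A weighted OCA is *polynomially ambiguous* if the number of accepting runs is bounded by some polynomial in the length of the word.

A *DOCA* is a deterministic, complete OCA in which a positive transition may instead be a *reset*. A reset is a list of states $q_0,\dots,q_{\pi-1}$, with $\pi$ at most the number of states. It leads from counter value $c$ to the configuration $(q_{c\bmod\pi},0)$. Up to polynomial changes in size, this is the classical deterministic model with ε-moves [VP75, BGJ13]. A *ROCA* [BPS22] is a DOCA without resets that accepts only at counter 0.

Angluin's teacher [Ang87] answers *membership queries* by returning $f(w)$. It answers *equivalence queries* by confirming a hypothesis or returning an arbitrary counterexample.

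### Previous results

**Learning.** Building on Neider and Löding [NL10], Bruyère, Pérez and Staquet [BPS22] learn ROCAs in exponential time. They need two additional kinds of query: counter values and partial equivalence. They ask whether one can remove partial equivalence queries, lower the complexity, and handle ε-moves.

Mathew, Penelle and Sreejith first reduced the number of queries to a polynomial [MPS25a]. They then learned DOCAs with plain resets ($\pi=1$) in polynomial time, provided that the teacher always returns a *minimal* counterexample [MPS25b]. Polynomial algorithms were claimed earlier [BR87, FR95], but later authors could not verify the proofs [BGJ13, BPS22].

**Equivalence.** DOCA equivalence is decidable [VP75]. Böhm, Göller and Jančar [BGJ13] proved a polynomial bound on shortest distinguishing words, and hence NL-completeness. Weighted equivalence is in P when the counter behaves deterministically [MPSS23]. There are also positive results for unambiguous counter automata without zero tests [ABHT20, CH22].

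Multiplicity equivalence of pushdown automata is a long-standing open problem [FJKW14]. It is decidable on bounded languages; see [BCN+23]. To my knowledge, decidability was open for weighted OCAs, and even for unambiguous OCAs.

### New results

Below, $n$ is the total number of states involved.

**Theorem 1.** Over any field, two inequivalent weighted OCAs differ on a word of length $2^{\mathrm{poly}(n)}$. This word can be chosen to be a product of $\mathrm{poly}(n)$ powers of words of length $\mathrm{poly}(n)$. Equivalence is decidable over every computable field, and is in PSPACE over ℚ and over each finite field.

**Theorem 2.** Two inequivalent polynomially ambiguous weighted OCAs differ on a word of length $\mathrm{poly}(n)$. Their equivalence is decidable in polynomial time over ℚ and over each finite field. In particular, language equivalence of unambiguous OCAs is in P.

**Theorem 3.** Over each finite field, polynomially ambiguous weighted OCAs can be learned from Angluin's teacher in time polynomial in $n$, $|\Sigma|$ and the length of the longest counterexample. The learner asks $\mathrm{poly}(n)$ equivalence queries, whose hypotheses are weighted OCAs with $\mathrm{poly}(n)$ states. With $K=\mathbb F_2$, this learns the languages of unambiguous OCAs.

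**Theorem 4.** DOCAs can be learned from Angluin's teacher within the same bounds, using DOCAs as hypotheses. The same holds for ROCAs, using ROCAs as hypotheses.

For *language* equivalence, unambiguity cannot be relaxed even to two accepting runs per word. Indeed, inclusion of deterministic OCAs is undecidable [Val73], and $L_1\subseteq L_2$ if and only if $L_1\cup L_2=L_2$.

The nondeterministic and weighted automata considered here have no ε-moves. The hypotheses of Theorem 3 need not be unambiguous. The polynomials are large, and I have not optimized them.

### Method

Far from counter 0, a word acts by a matrix of Laurent polynomials in one variable. The span of these matrices grows only linearly with the word length. Hence every word that is not nearly periodic contains the leading word of a short linear relation between them. Such a relation acts on configurations with small rank, so a least counterexample contains few of these factors.

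I use several known ideas:

- the Morse–Hedlund argument behind Bergman's gap theorem [KL00];
- first-passage equations [EWY10], with a degree bound on orders of vanishing in the spirit of [BCN+23];
- the kernel method for lattice paths [BF02];
- the cycle criterion for polynomial ambiguity [WS91].

The learners use weighted observation tables [BBB+00] and the counterexample analysis of [RS93]. Splitting a hypothesis into a finite part and periodic parts follows [NL10, MPS25b].

## 2. The linear algebra of a counter

Identify the configuration $(q,c)$ with the row vector $z^ce_q$ in $V=K[z]^n$. Let $V_h$ be the space of vectors of degree at most $h$.

Reading a letter $a$ is a $K$-linear map $\xi\mapsto\xi\cdot a$. Extend this action to the algebra $K\langle\Sigma\rangle$ of linear combinations of words, where degree means greatest word length. Then
$$f(p)=\beta(\alpha\cdot p)$$
for an initial vector $\alpha\in V_0$ and a linear functional $\beta$. Call the automaton *normal* if it accepts only at counter 0, so that $\beta(\xi)$ depends only on $\xi(0)$.

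The *symbol* $A_a$ of a letter is an $n\times n$ matrix over $K[z^{\pm1}]$. Each positive $a$-transition from $q$ to $q'$, with weight $c$ and counter effect $e$, contributes $cz^e$ to the entry $(q,q')$. Extend $a\mapsto A_a$ to an algebra homomorphism $p\mapsto A_p$. If $\deg p\le\ell$, then the exponents in $A_p$ lie in $[-\ell,\ell]$, and
$$V_h\cdot p\subseteq V_{h+\ell},\qquad \xi\cdot p=\xi A_p\quad\text{for }\xi\in z^\ell V.\tag{1}$$

Call the automaton **tame** if, for every nonempty word $v$, the determinant $\det(I-tA_v)$ is a product of factors $\varphi(t^bz^e)$. Here $\varphi$ is a polynomial over $K$ with $\varphi(0)=1$, and $b\ge1$, $e\in\mathbb Z$. Disjoint unions of tame automata are tame. We prove Theorems 2 and 3 for all tame automata.

**Lemma 1.** Every weighted OCA, and every DOCA viewed as a 0/1-valued function, can be converted in polynomial time to an equivalent normal weighted OCA. Its positive transitions are exactly the original positive transitions other than resets. Its vector after any word is the image of the original vector under a fixed injective linear map.

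*Proof.* Let $\xi$ be the vector of the original automaton. For each $\pi\le n$, add $n\pi$ states, used only at counter 0, to hold the coordinates of $\xi\bmod(z^\pi-1)$.

The residues of $\xi\cdot a$ are linear functions of $\xi(0)$ and the residues of $\xi$. So is the contribution of the resets to $\xi\cdot a$. Both can therefore be computed by zero transitions of effect 0. The output is a linear function of $\xi(0)$ and $\xi(1)$, and both are now available at counter 0. ∎

**Lemma 2.** A polynomially ambiguous weighted OCA with $n$ states is equivalent to a tame one with $n(n+1)$ states. The normal form of a DOCA is tame.

*Proof.* Call a state $q$ *high* if some accepting run visits $(q,c)$ with $c>n$. Fix such a visit.

Among the last preceding visits to the levels $1,\dots,n+1$, two have the same state. Repeating the segment between them shows that, for some $d\ge1$, every $(q,c+jd)$ with $j\ge0$ is reachable in $O(j+1)$ steps.

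Similarly, for some $d'\ge1$, every $(q,c+jd')$ has an accepting continuation of length $O(j+1)$. If the rest of the run never reaches 0, shift it upwards. Otherwise use its first visits to the levels $n+1,\dots,1$.

Suppose there are two distinct closed walks $\gamma,\gamma'$ at $q$, made of positive transitions and with the same label. Then $\gamma\gamma'$ and $\gamma'\gamma$ are distinct and have the same label, the same length $b$ and the same effect $e$. Let $i$ be a multiple of $dd'$. We can reach $(q,c+ib)$, follow any sequence of $i$ of these two walks, and accept from $(q,c+i(b+e))$. This gives $2^i$ accepting runs on one word of length $O(i)$, a contradiction.

Now store $\min(c,n)$ in the state and $\max(c-n,0)$ in the counter. Delete the positive transitions whose source is not high. No accepting run is lost, and no state has two distinct closed positive walks with the same label.

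Given $v$, form the multigraph with one edge for each positive walk labelled $v$. No vertex has two outgoing edges inside its strongly connected component. Otherwise they would extend to closed walks $\gamma,\gamma'$ with $\gamma\gamma'\ne\gamma'\gamma$. So each component is a single cycle or has no edge, and $\det(I-tA_v)$ is a product of factors $1-ct^bz^e$.

For a DOCA, every vertex has at most one outgoing edge, so the same conclusion holds. ∎

From now on we fix a normal automaton with $n$ states.

## 3. Powers of one word

Fix a nonempty word $v$ and $h\ge0$. Define linear maps $C_k:V_h\to V_h$ by
$$\xi C_k=(\xi\cdot v^k)\bmod z^{h+1}.$$

**Lemma 3.** Let $\nu=n\max(|v|,h+1)$. Every $C_k$ lies in the span of the $C_j$ with $j\le3^{2\nu^2}$.

*Proof.* Group the counter values into consecutive blocks of size $\nu/n$. The action of $v$ is block tridiagonal, with $\nu\times\nu$ blocks. From block 0 it is given by matrices $Z_0,Z_1$. By (1), from every other block it is given by the same matrices $M_{-1},M_0,M_1$. The subscript is the change of block.

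Let $t$ mark the number of copies of $v$. Let $G(t)$ be the generating matrix of first passages from a block to the one below it. Let $R(t)$ be that of all paths from block 0 to block 0. Then
$$G=t(M_{-1}+M_0G+M_1G^2),\qquad R=I+t(Z_0+Z_1G)R.$$

These are $2\nu^2$ equations of degree at most 3 in the unknowns $(t,G,R)$. At the point $(0,0,I)$, their Jacobian with respect to $(G,R)$ is the identity. Over the algebraic closure of $K$, this point therefore lies on a unique component $\Gamma$ of the solution set. This component is a curve, smooth at the point, with local parameter $t$. Bézout's inequality [Hei83] gives $\deg\Gamma\le3^{2\nu^2}$.

A hyperplane not containing $\Gamma$ meets it at any point with multiplicity at most $\deg\Gamma$. Hence a linear form in the entries of $R(t)$ is either zero or has order at most $3^{2\nu^2}$ in $t$. Since $C_k$ is a submatrix of the coefficient of $t^k$ in $R$, a linear functional that kills the listed $C_j$ kills every $C_k$. ∎

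For a tame automaton, write $\det(I-tA_v)=\Delta_+\Delta_-$, where $\Delta_+$ collects the factors with $e>0$. Then
$$\Delta_+=\sum_{i=0}^n\delta_i(z)t^i\in1+tzK[t,z],\qquad \deg_z\Delta_+\le n|v|,\qquad \Delta_-\in1+tK[t,z^{-1}].$$

The next lemma says that a polynomial in $v$ removes everything that stays near counter 0.

**Lemma 4.** Suppose the automaton is tame. There is a monic polynomial $\chi$ over $K$, of degree polynomial in $n,|v|,h$, with the following property. For every $\xi\in V_h$, the vectors $g_k=\xi\cdot\chi(v)v^k$ satisfy:

1. $g_k\in z^jV$ whenever $k\ge nj$;
2. $\sum_{i=0}^n\delta_i(z)g_{k-i}=0$ whenever $k\ge n$.

*Proof.* Write $\eta\cdot v=\eta A_v+\eta J$. The $K$-linear map $J:V\to K[z^{\pm1}]^n$ kills $z^{|v|}V$, and its image has exponents in $[-|v|,2|v|]$. The series $F=\sum_kt^k\,\xi\cdot v^k$ satisfies
$$F(I-tA_v)=\xi+tFJ.\tag{2}$$

Multiplying by the adjugate of $I-tA_v$ shows that all $z$-exponents of $F\Delta_+\Delta_-$ are at most $H=h+(n+1)|v|$. Since $\Delta_-^{-1}\in K[z^{-1}][[t]]$, the same is true of $Y=F\Delta_+$. Also $Y$ has no negative exponents. Thus $Y\in V_H[[t]]$.

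Put $\Theta=\sum_{i<|v|}(1-\Delta_+)^i$, so that $\Delta_+^{-1}\equiv\Theta\pmod{z^{|v|}}$. Equation (2) becomes
$$Y(I-tA_v)-t\Delta_+\,\big((Y\Theta)J\big)=\Delta_+\xi.$$
This is a finite linear system for the $n(H+1)$ coordinates of $Y$. Its coefficients lie in $K[t]$ and have degree at most $n|v|+1$. Its matrix does not depend on $\xi$.

The matrix has full column rank over $K(t)$. Indeed, a polynomial solution $Y_0$ of the homogeneous system gives a power series $F_0=Y_0/\Delta_+$ with $F_0=tF_0\cdot v$, which forces $F_0=0$.

Let $d=n(H+1)(n|v|+1)$. By Cramer's rule there is a nonzero $\omega\in K[t]$, independent of $\xi$, such that $\omega$ and $\omega Y$ are polynomials of $t$-degree at most $d$. Since $Y$ is a power series, we may cancel powers of $t$ and scale so that $\omega(0)=1$.

Let $\chi(\zeta)=\zeta^d\omega(1/\zeta)$. Then $g_k$ is the coefficient of $t^{k+d}$ in
$$\omega F=\omega Y/\Delta_+=\omega Y\sum_{i\ge0}(1-\Delta_+)^i.$$
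The term $(1-\Delta_+)^i$ is divisible by $z^i$ and has $t$-degree at most $ni$. This proves the first claim. The second follows by taking the coefficient of $t^{k+d}$ in $\Delta_+\omega F=\omega Y$. ∎

Multiplying $\chi(\zeta)$ by a power of $\zeta$ preserves both claims, so its degree can be increased at will. The first claim with $j=h+1$ gives the following.

**Corollary 5.** For a tame automaton, $(C_k)$ satisfies a monic linear recurrence over $K$ of order polynomial in $n,|v|,h$.

## 4. The structure lemma and equivalence

Order words first by length and then lexicographically. This order is compatible with concatenation. Put
$$L=4n^2,\qquad B=2n^2(2L+1).$$

Choose $\kappa$ such that, for $h=2L+B$ and $1\le|v|\le B$, the maps $C_0,\dots,C_{\kappa-1}$ span all the $C_k$. By Section 3 we can take $\kappa=2^{\mathrm{poly}(n)}$ in general, and $\kappa=\mathrm{poly}(n)$ for tame automata.

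A factor $s$ of a word $w$ is *reducible in $w$* if $|s|\le L$ and $A_s$ is a $K$-linear combination of the symbols of factors $s'<s$ of $w$. The empty word is not reducible.

**Lemma 6.** Let $u$ be a factor of $w$ containing no factor that is reducible in $w$. Then $u=u'v^ku''$ with $v$ nonempty, $k\ge0$, and $|u'|,|v|,|u''|\le B$.

*Proof.* We may assume $|u|>B$. The factors of $u$ of length at most $L$ have linearly independent symbols. Hence there are at most $n^2(2L+1)=B/2$ of them.

For $0\le j\le L$, let $c_j$ count the distinct factors of length $j$ that start at one of the positions $0,\dots,|u|-L$. Then $1=c_0\le\dots\le c_L$, and
$$\sum_jc_j\le n^2(2L+1)<1+2+\dots+(L+1).$$
So $c_j=c_{j+1}$ for some $j<L$.

At each of these positions, the factor of length $j$ therefore determines the factor of length $j+1$. It thus determines both the current letter and the factor of length $j$ at the next position. Two positions $i<i'\le B/2$ carry the same factor of length $j$. Hence $u$ has period $i'-i$ from position $i$ to position $|u|-L$, which gives the factorization. ∎

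A *splice* of $w$ is a concatenation of at most six factors of $w$. There are polynomially many splices in $|w|$. Call $w$ **rigid** if $\alpha\cdot w$ is not in the span of the vectors $\alpha\cdot w'$, where $w'$ ranges over the splices of $w$ with $w'<w$.

**Lemma 7 (structure).** Every rigid word has the form
$$w=u_0s_1u_1\cdots s_mu_m,\qquad m\le2nL,\quad |s_i|\le L,$$
where each $u_i$ has the form in Lemma 6, with exponent less than $\kappa$ if $i<m$. In particular,
$$w=xv^ku,\qquad |x|\le X:=2nL\big(L+(\kappa+2)B\big)+B,\quad 1\le|v|\le B,\quad |u|\le B.\tag{3}$$
The least word $w$ with $f(w)\ne0$ is rigid, and its last exponent is also less than $\kappa$.

*Proof.* Scan $w$ from left to right, each time cutting off the reducible factor $s_i$ that ends first. The remaining pieces $u_i$ satisfy Lemma 6.

Write $w=x_is_iy_i$ for the $i$th occurrence. Reducibility gives an element
$$r_i=s_i-(\text{a combination of smaller factors of }w)\qquad\text{with }A_{r_i}=0.$$
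By (1), $r_i$ kills $z^LV$, so $V\cdot r_i\subseteq V_{2L-1}$. Put $\rho_i=x_ir_i$ for $i\ge1$, and $\rho_0=\varepsilon$.

*The number of pieces.* The vectors $\alpha\cdot\rho_1,\dots,\alpha\cdot\rho_m$ lie in a space of dimension $2nL$. If $m>2nL$, then $\alpha\cdot\rho_i=\sum_{1\le j<i}c_j\,\alpha\cdot\rho_j$ for some $i$.

Apply $y_i$ to both sides. The element $\rho_iy_i$ is $w$ plus a combination of smaller splices. Each $\rho_jy_i$ with $j<i$ is a combination of shorter splices. This contradicts rigidity.

*The exponents.* Let $i<m$ and $u_i=u'v^ku''$. Consider
$$p_j=\rho_i\,u'v^ju''\,r_{i+1}y_{i+1}.$$
With $h=2L+B$, the vector $\alpha\cdot\rho_iu'$ lies in $V_h$, and $u''r_{i+1}$ kills $z^{h+1}V$. So $\alpha\cdot p_j$ is a fixed linear function of $C_j$.

If $k\ge\kappa$, then $\alpha\cdot p_k$ is a combination of the $\alpha\cdot p_j$ with $j<k$. But $p_k$ is $w$ plus a combination of smaller splices, and each $p_j$ with $j<k$ is a combination of shorter splices. This again contradicts rigidity.

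*The least word.* If $w$ is least with $f(w)\ne0$, applying $\beta$ shows that it is rigid. Write $u_m=u'v^ku''$. Since the automaton is normal, $f(\rho_mu'v^ju'')$ is a fixed linear function of $C_j$. It vanishes for $j<k$ and equals $f(w)$ for $j=k$. Hence $k<\kappa$. ∎

**Proof of Theorem 1.** Take the disjoint union of the two automata, negate the final weights of the second, and apply Lemma 1. Lemma 7 gives the stated distinguishing word, and hence decidability.

For the space bound, guess this word with its exponents in binary. Its value is obtained from a product of exponentially many matrices of exponential dimension, whose entries are computable in polynomial space. Iterated matrix multiplication over ℤ or a fixed finite field takes space polylogarithmic in the input size [Coo85]. Over ℚ, first clear denominators. So the value can be tested in polynomial space, and Savitch's theorem removes the guess. ∎

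**Proof of Theorem 2.** By Lemmas 2 and 1, the difference of the two functions has a normal tame automaton of polynomial size. Lemma 7 then bounds the length of a distinguishing word by a polynomial.

The algorithm can work with the disjoint union of the original automata. For each length $j$ up to the bound, keep a set of words of length $j$ whose vectors form a basis of $\operatorname{span}\{\alpha\cdot w:|w|=j\}\subseteq V_j$. Obtain the next set by appending letters and using Gaussian elimination. Test the difference on all words kept. ∎

## 5. Learning weighted automata

Let $K$ be a fixed finite field and let the target be normal and tame. Then $X$ in (3) is polynomial in $n$. We first assume that the learner knows $n$.

The hypothesis will use its counter to record the exponent $k$ in (3). The next lemma shows why finitely many states suffice for the rest.

**Lemma 8.** There are $d,\lambda,E$, polynomial in $n$ and with $\lambda>B$, such that the following holds. For $|x|\le X$ and $1\le|v|\le B$ there is a monic $\chi$ of degree $d$ for which the vectors $g_k=\alpha\cdot x\chi(v)v^k$ satisfy, for all $k\ge E$:

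**(a)** $\beta(g_k\cdot y)=0$ for every word $y$ with $|y|\le\lambda$.

**(b)** For every word $y$ of length $\lambda$,
$$g_k\cdot y=\sum_{|e|\le E}\sum_{y'}c_{e,y'}\;g_{k+e}\cdot y'.$$
Here the scalars do not depend on $k$, the words $y'<y$ are splices of $y$, and terms with $e\ne0$ have $|y'|<\lambda$.

*Proof.* Take $\chi$ from Lemma 4 with $h=X$, padded to a common degree $d$. Put
$$D=n^2B,\qquad\lambda=(D+2)B,\qquad E=nBD+n(\lambda+1).$$
For $k\ge n(\lambda+1)$ we have $g_k\in z^{\lambda+1}V$. This gives (a), and also $g_k\cdot y=g_kA_y$ for $|y|\le\lambda$.

If $y$ has a reducible factor, replacing that factor proves (b) with $e=0$. Otherwise Lemma 6 gives $y=y_1s^Dy_2$ with $1\le|s|\le B$.

By tameness, the leading coefficient of $\Delta_+$ as a polynomial in $z$ is a monomial in $t$. Its constant coefficient is 1. Hence
$$\mathcal R=K[t^{\pm1},z^{\pm1}]/(\Delta_+)$$
is free over $K[t^{\pm1}]$, with basis $z^i$ for $0\le i<\deg_z\Delta_+\le nB$. In this basis, multiplication by $z$ or $z^{-1}$ has $t$-exponents in $[-n,n]$.

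Thus $A_s$ acts on the free module $\mathcal R^n$, of rank at most $D$, by a matrix with $t$-exponents in $[-nB,nB]$. The Cayley–Hamilton theorem gives
$$A_s^D-\sum_{i<D}c_i(t)A_s^i=\Delta_+\,\Omega\tag{4}$$
for a matrix $\Omega$ over $K[t^{\pm1},z^{\pm1}]$. The $t$-exponents of the $c_i$ lie in $[-nBD,nBD]$, and therefore so do those of $\Omega$. If $\Delta_+=1$, take all $c_i=0$.

Let $t$ act on sequences by $(tg)_k=g_{k-1}$. Lemma 4 says that $(\Delta_+g)_k=0$ for $k\ge n$. Multiply (4) by $A_{y_1}$ on the left and by $A_{y_2}$ on the right, and apply it to $g$ at an index $k\ge E$. The right side vanishes, so
$$g_k\cdot y=\sum_{i<D}(c_ig)_k\cdot y_1s^iy_2.$$
This is (b). ∎

### Tables

Put $\ell=X+(d+2E+1)B+\lambda$.

A *test* is a pair of words $(x',s)$. Its value on $p\in K\langle\Sigma\rangle$ is $f(x'ps)$, which is obtained by membership queries. A *table* is a finite set of tests. Relative to a table, $p\approx p'$ means that each of its tests has the same value on $p$ and $p'$.

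The learner keeps a *main table*, whose tests have $x'=\varepsilon$. It also keeps *auxiliary tables*. Each of these is attached to a pair $(x,v)$, and its tests have $x'\in xv^*$.

Tables start empty and change only by *refinement*: adding a test that is nonzero on some $p\approx0$ with $\deg p\le\ell$. By (1), the action of any $p$ of degree at most $\ell$ is determined by its restriction $V_\ell\to V_{2\ell}$. The tests of a table are linearly independent functionals of this restriction. So each table is refined at most
$$M=n^2(\ell+1)(2\ell+1)$$
times, however long its tests are.

**The basis of a table.** Build a set $P$ of words as follows. The *candidates* are $\varepsilon$ and the words $pa$ with $p\in P$, $|p|<\ell$ and $a\in\Sigma$. Process them in increasing order. Add a candidate to $P$ if it is not $\approx$ to a linear combination of earlier members. Then $|P|\le M$.

For each candidate $c$, let $N(c)$ be the combination of members $\le c$ with $N(c)\approx c$. Extend $N$ to all elements of degree at most $\ell$ by linearity and by $N(ya)=N(N(y)a)$. Induction on the word $y$ gives two facts:

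- $N(y)$ is a combination of members of $P$ that are $\le y$.
- $y-N(y)$ is a combination of elements $(c-N(c))s$, where $c$ is a candidate and $s$ is a suffix of $y$.

**Checks.** To *check* $y$ in the main table, verify that $y\approx N(y)$. To check it in an auxiliary table, verify that $v^jy\approx v^jN(y)$ for all $0\le j\le d+2E$.

Suppose a check fails on the test $(x',s')$. By the second fact, some test $(x'v^j,ss')$ is nonzero on some $c-N(c)$. In the main table the factor $v^j$ is absent. Adding this test is a refinement, and the test is found with polynomially many membership queries.

After every refinement, the construction below starts again with the current tables. A refinement of the main table also discards all auxiliary tables. We may therefore describe the construction assuming that all its checks succeed.

### Constructing a hypothesis

**Step 1: border words.** Compute $P,N$ for the main table. Call $w\in P$ a *border word* if $|w|=\ell$. Check every splice $w'<w$ of every border word $w$.

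Each border word is then rigid. Otherwise it would be $\approx$ to a combination of the $N(w')$, and hence of smaller members of $P$.

By Lemma 7, the learner can find and fix a factorization $w=xv^mu$ with the bounds in (3). The choice of $\ell$ ensures $m\ge d+2E$. Give $w$ an auxiliary table attached to $(x,v)$.

**Step 2: states for a border word.** In this step, $\approx$, $P'$ and $N'$ refer to the auxiliary table of $w$. Put
$$S=\{u\}\cup\{y\in P':|y|<\lambda\}.$$
Check all words in $S\Sigma$. For each $y\in P'$ of length $\lambda$, also check all its splices $y'<y$. Let
$$W=\big\{\theta\in\operatorname{span}\{v^iy:0\le i\le d,\ y\in S\}\ :\ f(xv^k\theta)=0\text{ for all }k\ge E\big\}.$$

This space is computable. By Corollary 5 with $h=\ell$, the sequence $k\mapsto f(xv^k\theta)$ satisfies a monic recurrence of known polynomial order. So it suffices to query that many consecutive values of $k$, starting at $E$.

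For a subspace $U\subseteq W$, let $Z(U)$ be the space of elements that are $\approx$ to a member of $\sum_{|e|\le E}v^{E+e}U$. Compute the largest $U\subseteq W$ satisfying
$$v^EUa\subseteq Z(U)\qquad\text{for all }a\in\Sigma.\tag{5}$$
To do so, start from $U=W$ and repeatedly keep only those $\theta\in U$ with $v^E\theta a\in Z(U)$ for all $a$. This stabilizes after at most $\dim W$ rounds of linear algebra.

**Claim.** $U$ contains $U_0=\chi(v)\operatorname{span}S$, with $\chi$ as in Lemma 8.

*Proof.* Lemma 8(a) gives $U_0\subseteq W$. It remains to prove (5) for $U_0$.

We first show that $v^E\chi(v)y\in Z(U_0)$ for all $y\in P'$ with $|y|\le\lambda$, by induction along the word order. This is immediate if $|y|<\lambda$. If $|y|=\lambda$, then Lemma 8(b) holds in every left context from $xv^*$. Together with the checks, it gives
$$v^E\chi(v)y\ \approx\ \sum c_{e,y'}\,v^{E+e}\chi(v)N'(y').$$
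If $|y'|<\lambda$, then $N'(y')\in\operatorname{span}S$, so the term lies in $Z(U_0)$. Otherwise $e=0$, and $N'(y')$ involves only members of $P'$ smaller than $y$. The induction hypothesis applies to these.

Finally, for $y\in S$ and $a\in\Sigma$, the checks give
$$v^E\chi(v)ya\approx v^E\chi(v)N'(ya)\in Z(U_0).\qquad∎$$

By the claim, linear algebra finds an element $\theta_1=\chi'(v)u\in U$ with $\chi'$ monic of degree $d$. Extend it to a basis $\theta_1,\theta_2,\dots$ of $U$. For each $i$ and $a$, use (5) to choose scalars with
$$v^E\theta_ia\approx\sum_{j,\ |e|\le E}c^{i,a}_{j,e}\,v^{E+e}\theta_j.\tag{6}$$

**Step 3: the automaton.** Each configuration $\gamma$ of the hypothesis $\mathcal H$ represents an element $[\gamma]\in K\langle\Sigma\rangle$. There are two kinds:

- words $p\in P$ with $|p|<\ell$, with $[p]=p$ and final weight $f(p)$;
- triples $(w,i,k)$ with $w$ a border word and $k\ge E$, with $[(w,i,k)]=xv^k\theta_i$ and final weight 0.

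Since $U\subseteq W$, the final weight of every $\gamma$ is $f([\gamma])$. The initial vector is $N(\varepsilon)$. The transitions on a letter $a$ are as follows.

- From $p$, go to $N(pa)$, with each border word $w$ in it replaced by
$$(w,1,m-d)+N(w-xv^{m-d}\theta_1).$$
- From $(w,i,k)$, go to $\sum c^{i,a}_{j,e}\,(w,j,k+e)$, with each triple having $k+e<E$ replaced by $N(xv^{k+e}\theta_j)$.

In both replacements, the argument of $N$ has degree less than $\ell$. For the first, this is because $\chi'$ is monic. For the second, it follows from the choice of $\ell$. So these values of $N$ contain no border words. Check, in the main table, all words occurring in these arguments.

To obtain a weighted OCA, put $\mu=\ell+1>2E$. Store $k\bmod\mu$ in the state and $\lfloor k/\mu\rfloor$ in the counter. Configurations of the first kind have counter 0. All moves between the two kinds take place at counter 0, and every other move changes the counter by at most one. The number of states is polynomial in $n$.

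### Using a counterexample

Extend $[\cdot]$ linearly. By (6) and the checks, every configuration $\gamma$ and letter $a$ satisfy
$$[\gamma]a-[\gamma\cdot a]=p_0+xv^{k-E}p_1,\qquad \deg p_0,\deg p_1\le\ell.\tag{7}$$
Here $p_0\approx0$ in the main table. The second term is present only for $\gamma=(w,i,k)$. In that case $p_1$ is the difference of the two sides of (6), so $p_1\approx0$ in the table of $w$.

Let $y=a_1\cdots a_r$ be a counterexample to $\mathcal H$, and let $\eta_i$ be the vector of $\mathcal H$ after $i$ letters. Since $\mathcal H(y)=f([\eta_r])$, telescoping gives
$$0\ne f(y)-\mathcal H(y)=f\big((\varepsilon-N(\varepsilon))y\big)+\sum_{i=1}^rf\big(([\eta_{i-1}]a_i-[\eta_i])\,a_{i+1}\cdots a_r\big).$$

If the first term is nonzero, the test $(\varepsilon,y)$ refines the main table. Otherwise, for some instance of (7) and some suffix $s$ of $y$, either $f(p_0s)\ne0$ or $f(xv^{k-E}p_1s)\ne0$. Then $(\varepsilon,s)$ refines the main table, or $(xv^{k-E},s)$ refines an auxiliary table. Only values $k\le\ell+Er$ occur, so the refinement is found in polynomial time.

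**Proof of Theorem 3.** By Lemmas 2 and 1, we may assume that the target is normal and tame. The learner repeatedly constructs $\mathcal H$, asks an equivalence query, and refines a table if the answer is negative.

The main table is refined at most $M$ times. While it is unchanged, there are at most $M$ auxiliary tables, each refined at most $M$ times. So there are $O(M^3)$ refinements and equivalence queries in total.

A failed check lengthens an existing test by at most $2\ell$ letters. A counterexample $y$ gives a test of length polynomial in $n$ and $|y|$. Hence the total time is polynomial.

If $n$ is unknown, try $n=1,2,\dots$. Abandon a trial when a required object does not exist or a bound above is exceeded. Every trial takes polynomial time, and the trial with the correct $n$ succeeds. ∎

## 6. Learning with deterministic hypotheses

We now prove Theorem 4. Work over $\mathbb F_2$, and let $n$ bound the number of states of both the target DOCA and its tame normal form. Keep $B$ and $X$ from Section 4. Redefine the other parameters as
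$$j_0=n(X+nB+1),\qquad X'=X+j_0B,\qquad B'=nB,$$
$$\lambda=(n+1)B',\qquad E=3\lambda,\qquad \ell=X'+(2E+n+1)B'+\lambda.$$

Use the main table as before, with one change. A candidate joins $P$ if it is not $\approx$ to any *single* earlier member, and $N(c)$ is the member equivalent to $c$. Checks and refinements work as before. The members of $P$ reach distinct configurations with counter at most $\ell$, so $|P|\le n(\ell+1)$.

After the checks of Step 1, a border word $w$ reaches a different configuration from each of its smaller splices. By Lemma 1, distinct configurations give linearly independent vectors in the normal form. So $w$ is rigid.

### Finding an increasing cycle

Call $(x,v)$ a *pump* if $x$ leads to a configuration $(q,c)$ from which $v$ leads to $(q,c+\delta)$, with $\delta>0$, using only positive transitions and no reset. Then $xv^k$ leads to $(q,c+\delta k)$ for every $k\ge0$.

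**Claim.** Every border word has a factorization
$$w=xv^mu,\qquad|x|\le X',\quad1\le|v|\le B',\quad|u|\le B',\tag{8}$$
in which $(x,v)$ is a pump.

*Proof.* Write $w=x_0v_0^ku_0$ as in (3). Then $k\ge j_0$. The prefixes of $w$ reach distinct configurations. So there is a first $j\le j_0$ for which the counter after $x_0v_0^j$ exceeds $X+nB$.

We have $j>n$. During the last $n$ copies of $v_0$, the counter is positive and there is no reset. Two of the $n+1$ boundaries of these copies have the same state, say $b\le n$ copies apart.

By determinism, the states after $x_0v_0^{j-b}$ and $x_0v_0^j$ are also equal. The second counter value is larger, by the choice of $j$. So $(x_0v_0^{j-b},v_0^b)$ is a pump, and it gives (8). ∎

Every factorization satisfying the bounds in (8) has $m\ge2E+n$.

### Finding transition rules

The learner tries every factorization satisfying these bounds, each with its own auxiliary table. Start with $S=\{u\}$. For each $y\in S$ and $a\in\Sigma$, look for one of the following:

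- a *shift rule* $v^Eya\approx v^{E+e}y'$, with $y'\in S$ and $|e|\le E$;
- a *reset rule* $v^Eya\approx v^{E+\pi}ya$, with $1\le\pi\le n$.

If neither exists, add $ya$ to $S$. This supplies a shift rule with $e=0$.

The attempt fails if $|S|$ exceeds $nB'$. It also fails if, for some $y\in S$, the sequence $f(xv^ky)$ for $k\ge E$ is not constant. Corollary 5 allows this to be tested with polynomially many queries.

**Claim.** The attempt succeeds when $(x,v)$ is a pump.

*Proof.* All words $y$ and $ya$ considered have length at most $\lambda$. For $k\ge\lambda$, read such a word after $xv^k$. Up to its first reset, if any, it uses a sequence of positive transitions that does not depend on $k$.

If there is a reset, of period $\pi$, then the resulting configuration depends only on $k\bmod\pi$. This cannot happen for $u$, since the smaller splice $xv^{m-\pi}u$ would reach the same configuration as $w$. If it happens for $ya$, a reset rule exists. So no member of $S$ causes a reset.

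Thus, for $y\in S$ and $k\ge\lambda$, the word $xv^ky$ leads to a configuration $(q_y,c+\delta k+c_y)$ with $|c_y|\le\lambda$ and positive counter. In particular, acceptance does not depend on $k$.

Suppose $ya$ causes no reset and
$$(q_{ya},\,c_{ya}\bmod\delta)=(q_{y'},\,c_{y'}\bmod\delta)$$
for some $y'\in S$. Then the shift rule with $e=(c_{ya}-c_{y'})/\delta$ holds, because $|e|\le2\lambda$ and $E+e\ge\lambda$. Hence the members of $S$ have distinct such pairs, and $|S|\le n\delta\le nB'$. ∎

### The hypothesis

Choose one successful factorization for each border word, and one rule for each pair $(y,a)$. The configurations are the words $p\in P$ with $|p|<\ell$, and the triples $(w,y,k)$ with $y\in S$ and $k\ge E$. A triple represents the word $xv^ky$.

A configuration accepts if the word it represents is in the target language. For triples, this does not depend on $k$. The initial configuration is $\varepsilon$. On a letter $a$:

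- From $p$, go to $N(pa)$, or to $(w,u,m)$ if $N(pa)$ is a border word $w$.
- From $(w,y,k)$ with a shift rule, go to $(w,y',k+e)$, or to $N(xv^{k+e}y')$ if $k+e<E$.
- From $(w,y,k)$ with a reset rule, go to $N(xv^{k'}ya)$, where $E\le k'<E+\pi$ and $k'\equiv k\pmod\pi$.

The arguments of $N$ in the last two cases are shorter than $\ell$. Check all of them in the main table.

Encode $k$ as in Section 5. The last kind of move then depends only on the state and on the counter modulo $\pi$, so it is a reset. We obtain a DOCA of polynomial size.

Equation (7) holds for the first two kinds of move. For a reset move, $[\gamma]a-[\gamma\cdot a]$ equals
$$\big(xv^{k'}ya-N(xv^{k'}ya)\big)+\sum_{0\le i<(k-k')/\pi}xv^{k'+i\pi-E}\big(v^{E+\pi}ya-v^Eya\big).$$
This is a sum of terms of the two types in (7). So every counterexample again yields a refinement in polynomial time.

While the main table is unchanged, there are polynomially many auxiliary tables. The count of refinements and the search for $n$ therefore work as in Section 5.

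For a ROCA target, omit reset rules and require $f(xv^ky)=0$ for all $y\in S$ and $k\ge E$. Pumps still succeed, and every hypothesis is a ROCA. This proves Theorem 4. ∎
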